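\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,d}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Blowup for the focusing NLS on domains and manifolds]{Finite-time
blowup for the focusing nonlinear Schr\"odinger equation on general
domains, tori and compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that sufficiently negative energy forces finite-time blowup for
$i\partial_tu+\Delta u+|u|^{p-1}u=0$ on domains and manifolds, with no
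assumption of star-shapedness, symmetry or localization. More precisely,
a solution of mass at most $M$ that exists for a time $T$ has energy at
least $-C(1+T^{-2})$, where $C$ depends only on $M$, $p$ and the geometry.
For the mass-critical equation, in particular the 2D cubic equation, this
holds on every flat torus and on every smooth bounded or exterior domain
with the Dirichlet condition. When the critical index satisfies
$0<s_c<1/2$, it also holds on every compact Riemannian manifold, with the
Dirichlet or Neumann condition. At $s_c=1/2$, which includes the 3D cubic
equation, it holds below a mass threshold, and an example shows that such
a threshold is needed in general. The proof recasts Yang's mass-adaptive
virial multiplier as a supporting weight of a convex functional of the
density, a form in which it can be localized.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the focusing nonlinear Schr\"odinger equation (NLS)
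\begin{equation}\label{eq:nls}
 i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad u(x,0)=u_0(x),\qquad x\in\Omega,
\end{equation}
on a smooth Riemannian manifold $\Omega$ of dimension $d\ge1$. If
$\Omega$ has a boundary, we write $\nu$ for the outer normal and impose
either $u=0$ (Dirichlet) or $\partial_\nu u=0$ (Neumann). We always assume
that $\Omega$ is compact or flat. Here \emph{flat} means that $\Omega$ is
the closure of a smooth domain, with compact and possibly empty boundary,
in $\R^d/\Gamma$, where $\Gamma$ is a discrete group of translations of
any rank. Bounded domains, exterior domains, flat tori and waveguides
$\R^{d-n}\times\mathbb T^n$ are flat. The mass and the energy are
\[
 M(u)=\|u\|_{L^2}^2,\qquad
 E(u)=\frac12\|\nabla u\|_{L^2}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}.
\]

The Euclidean scaling preserves the $\dot H^{s_c}$ norm, where
$s_c=\frac d2-\frac2{p-1}$. We work in the range $0\le s_c\le1/2$. Its
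lower endpoint is the mass-critical power $p=1+4/d$, and its upper
endpoint is $p=1+4/(d-1)$. The 2D and the 3D cubic equations lie at
these two endpoints.

Unless stated otherwise, a \emph{solution} on an interval $I$ is a
function $u\in C(I;H^2)\cap C^1(I;L^2)$ satisfying \eqref{eq:nls} and the
boundary condition. In our range $H^2\subset L^{2p}$, and solutions
conserve mass and energy. For $d\le3$ we have $H^2\subset L^\infty$, and
the usual local theory (see \cite{BG,Caz}) provides a maximal solution on
an interval $(-T_*,T^*)$, whose $H^2$ norm diverges at each finite
endpoint. Our estimates are a priori bounds and hold in all dimensions.

\subsection{Blowup at large negative energy}
On $\R^d$, Glassey \cite{Glassey} showed that negative energy and finite
variance lead to blowup when $p\ge1+4/d$. For the 1D quintic equation,
Ogawa and Tsutsumi \cite{OT1} removed the variance assumption. Yang
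\cite{Yang} recently removed it for the 3D cubic equation by a
projection--averaging virial method, which Liu and Yang \cite{LY}
extended to $\R^d$ with $d\ge2$ and $0<s_c\le1/2$. The latter paper names
partially periodic geometries as an open direction.

Much less is known on other spaces. Kavian \cite{Kavian} carried
Glassey's argument over to star-shaped domains with the Dirichlet
condition. He also treated certain other domains for larger powers, and
gave examples with Neumann or periodic conditions. Ogawa and Tsutsumi
\cite{OT2} found sufficient conditions for the quintic equation on the
circle. Outside a convex obstacle, Landoulsi \cite{Landoulsi} proved
blowup for finite-variance data under further conditions on the power,
the obstacle or the symmetry of the data. On general domains, blowup
solutions of the mass-critical equation were constructed from Euclidean
ground states by Burq, G\'erard and Tzvetkov \cite{BGT1} and by Planchon
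and Rapha\"el \cite{PR}.

Negative energy alone cannot be the right criterion, since on a closed
manifold the nonzero spatially constant solutions are global and have
negative energy. The natural substitute for Glassey's theorem is the
following question.

\smallskip
\noindent\textbf{Problem.} Given $M>0$, does every solution of
\eqref{eq:nls} with mass at most $M$ and sufficiently negative energy
blow up in finite time?

\smallskip
To our knowledge, this was open even for the cubic equation on
$\mathbb T^2$ or on a general smooth bounded planar domain. Our main
result gives a positive answer, together with a bound on the lifespan.

\begin{theorem}\label{thm:main}
Let $M>0$, and assume one of the following.
\begin{enumerate}
\item[(i)] $s_c=0$, $\Omega$ is flat, and the boundary condition, if any,
is Dirichlet.
\item[(ii)] $0<s_c<1/2$, and $\Omega$ is compact or flat, with either
boundary condition.
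\item[(iii)] $s_c=1/2$, $\Omega$ is as in \textup{(ii)}, and $M\le M_0$
for a certain $M_0=M_0(\Omega)>0$.
\end{enumerate}
There is a constant $C=C(\Omega,p,M)>0$ such that every solution of
\eqref{eq:nls} on $[0,T]$ with $M(u)\le M$ satisfies
\begin{equation}\label{eq:main}
 E(u)\ge-C(1+T^{-2}).
\end{equation}
In particular, if $E(u)\le-2C$, then $u$ cannot exist on an interval
longer than $(2C/|E(u)|)^{1/2}$. In cases \textup{(ii)} and
\textup{(iii)} we also have
\begin{equation}\label{eq:average}
 \int_0^T\min\{t,T-t\}\,\|\nabla u(t)\|_{L^2}^2\dd t
 \le C\bigl(1+T^2+T^2E(u)_+\bigr),
\end{equation}
where $s_+=\max\{s,0\}$.
\end{theorem}

Data of mass at most $M$ and arbitrarily negative energy exist for every
$M>0$ if $s_c>0$, and for every $M$ above the Euclidean ground state mass
if $s_c=0$. In case (iii), dilating $\Omega$ by a factor multiplies $M_0$
by the same factor. The bound \eqref{eq:main} passes to $H^1$ limits of
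solutions. We record what this gives for the 2D cubic equation.

\begin{corollary}\label{cor:cubic}
Let $d=2$ and $p=3$. Let $\Omega$ be a flat torus, or a smooth bounded or
exterior planar domain with the Dirichlet condition. For every $M>0$
there is $E_*>0$ such that, if $u_0\in H^1_0(\Omega)$, $M(u_0)\le M$ and
$E(u_0)\le-E_*$, then the maximal $H^1$ solution has $T_*,T^*<\infty$,
and $\|\nabla u(t)\|_{L^2}\to\infty$ at both endpoints.
\end{corollary}

At neither endpoint of the range does the theorem hold in the generality
of case (ii).

\begin{proposition}\label{prop:example}
Let $\mathbb D$ be the closed unit disc. The cubic equation with the
Neumann condition, on $\mathbb D$ and on $\mathbb D\times\mathbb T$, has a
sequence of global solutions with bounded mass and with energy tending to
$-\infty$.
\end{proposition}

We do not treat $s_c>1/2$ or the mass-critical equation with a curved
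metric. We also do not decide whether the mass restriction in (iii) is
needed on closed manifolds or under the Dirichlet condition.

\subsection{Main ideas: convex functionals of the density}
Glassey's argument uses a weight $\Phi$ with $\nabla^2\Phi=-I$, for which
$\int\Phi|u|^2$ is uniformly convex in time when the energy is negative.
A closed manifold carries no such weight, since $\int\Delta\Phi=0$. On a
domain that is not star-shaped, the weight produces a boundary term of
the wrong sign. The weight must therefore follow the solution.

The key idea of \cite{Yang} is that the time derivative of a multiplier
has a favorable sign if the multiplier depends monotonically on the mass
distribution. We use this idea in the following form. Say that $\Phi$
\emph{supports} a functional $\Psi$ at $\rho$ if
\begin{equation}\label{eq:support}
 \Psi(\tilde\rho)\ge\Psi(\rho)+\int\Phi\,(\tilde\rho-\rho)
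\end{equation}
for all $\tilde\rho$ in the domain of $\Psi$. If $\Psi$ is a maximum of
affine functionals, any maximizer gives such a weight. The second time
derivative of $\Psi(|u(t)|^2)$ is then at least the virial expression of
the frozen weight. The family over which we maximize need not be convex,
and the maximizer may jump in time. We may thus restrict the family to
weights with small support and with the correct behavior at the boundary.

For $s_c>0$, the virial identity can absorb a small multiple of
$\|\nabla u\|_{L^2}^2$. We apply the one-dimensional construction of
\cite{Yang} in every coordinate of every chart of a fine atlas. Mass flows
between charts, so we need a version of that construction that does not
use conservation of mass.

For $s_c=0$, no such error is allowed, and we need a different
functional. Its weight is an exact paraboloid on finitely many small
balls. A penalty on the number and the size of the balls forces the mass
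outside them to be locally small. The clustering behind this step is in
the spirit of Graf's construction in many-body scattering \cite{Graf}.
Locally small mass is handled by a weighted Gagliardo--Nirenberg
inequality, as in \cite{OT1}. For $d\ge2$ that inequality fails at the
edge of a ball, where the gain in the tangential directions is much
smaller than the loss in the nonlinear term. We therefore split the edge
into infinitely many layers and let a projection move the loss in each
layer onto shells of very small mass. The gain from the next layer then
absorbs it.

Section~\ref{sec:weights} constructs the functionals, and
Section~\ref{sec:virial} proves the virial inequalities.
Theorem~\ref{thm:main} and Corollary~\ref{cor:cubic} are deduced in
Section~\ref{sec:proof}, and Proposition~\ref{prop:example} is proved in
Section~\ref{sec:example}.

\section{Construction of the multipliers}\label{sec:weights}

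The equation plays no role in this section. The first subsection is used
for $s_c>0$, and the other two for $s_c=0$.

\subsection{The one-dimensional multiplier}
Fix $0<\theta_0<\theta_1$ and put $L=\log(\theta_1/\theta_0)$. Let
$\mathcal D$ be the set of Lipschitz functions $m\ge0$ on $\R$, supported
in $[-1,1]$, with $\sqrt m\in H^1(\R)$ and $\int m\le\theta_0/4$.

\begin{lemma}\label{lem:line}
There is a functional $\Psi^{(1)}$ on $\mathcal D$ that is supported at
each $m\in\mathcal D$ by a function $\psi\in W^{3,\infty}(-2,2)$, even if
$m$ is even, with the following properties. With $h=-\psi''$ and an
absolute constant $C$,
\begin{gather}
 0\le\Psi^{(1)}(m)\le C\int m,\qquad
 \|\psi\|_{C^1}\le\frac C{\theta_0}\int m,\label{eq:line1}\\
 0\le h\le1,\qquad h=1\ \text{ on }\{m\ge\theta_1\},\label{eq:line2}\\
 \int m|h'|^2\dd z\le\frac C{L^2}\int|(\sqrt m)'|^2\dd z.\label{eq:line3}
\end{gather}
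\end{lemma}

The function $h$ and the pointwise bound behind \eqref{eq:line3} are
those of \cite[Section~2]{Yang}. We include the argument, since we use a
different variational problem.

\begin{proof}
Let $\G$ be the inverse of $-\partial_z^2$ on $(-2,2)$ with the Dirichlet
condition. It is symmetric and positive on $L^2(-2,2)$. Define
\[
 \Psi_\theta(m)=\sup_{k\in L^2(-2,2),\ k\le1}
   \ip{\G k}{m-\tfrac\theta2k},\qquad
 \Psi^{(1)}=\frac1L\int_{\theta_0}^{\theta_1}\Psi_\theta\frac{d\theta}\theta .
\]
For $m=0$ we take $\psi=0$. Otherwise, set $U_0=m$ and
\[
 U_r(z)=\frac2{r^2}\int_0^r(r-s)m(z+s)\dd s\quad(r\ne0),\qquad
 m^*=\max_{r\in\R}U_r .
\]
The maximum exists because $U_r(z)$ is continuous in $r$ and
$0\le U_r\le2|r|^{-1}\int m$. The function $m^*$ is Lipschitz and
positive, $m^*\ge m$, and $m^*(z)\le\theta_0$ for $|z|\ge3/2$.

We first identify the maximizer for $\theta\in[\theta_0,\theta_1]$. Let
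$h_\theta=1$ on $\{m^*>\theta\}$ and $h_\theta=m/\theta$ elsewhere. Choose
$q$ with $q''=m-\theta$, let $\widehat q$ be its least concave majorant
on $\R$, and put $D=\widehat q-q\ge0$. We have $D(z)=0$ exactly when the
tangent to $q$ at $z$ lies above $q$. Since
\[
 q(z+r)-q(z)-rq'(z)=\tfrac12r^2\bigl(U_r(z)-\theta\bigr),
\]
this gives $\{D>0\}=\{m^*>\theta\}\subset[-3/2,3/2]$. On $\{D=0\}$ the
majorant is differentiable with $\widehat q'=q'$, and it is affine on each
component of $\{D>0\}$. Hence $D'$ is Lipschitz and
$-D''=m-\theta h_\theta$ a.e. It follows that $D=\G(m-\theta h_\theta)$
and $\int h_\theta=\theta^{-1}\int m$. For every $k\le1$,
\[
 \ip{\G k}{m-\tfrac\theta2k}-\ip{\G h_\theta}{m-\tfrac\theta2h_\theta}
 =\ip{k-h_\theta}{D}-\tfrac\theta2\ip{\G(k-h_\theta)}{k-h_\theta}\le0 .
\]
So $h_\theta$ is a maximizer, and $\G h_\theta$ supports $\Psi_\theta$ at $m$.

Now let $h=L^{-1}\int_{\theta_0}^{\theta_1}h_\theta\dd\theta/\theta$ and
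$\psi=\G h$. Then $\psi$ supports $\Psi^{(1)}$ at $m$, it is even if $m$
is, and \eqref{eq:line2} holds. The bounds \eqref{eq:line1} follow from
$\int h\le\theta_0^{-1}\int m$ and $0\le\Psi^{(1)}(m)\le\int\psi m$. With
$\vartheta=\min\{\theta_1,\max\{m^*,\theta_0\}\}$, integration in $\theta$
gives
\[
 Lh=\log(\vartheta/\theta_0)+m(\vartheta^{-1}-\theta_1^{-1}).
\]
Thus $h$ is Lipschitz. We have $h'=0$ a.e.\ on $\{m^*\ge\theta_1\}$, and
$\vartheta\ge m^*\ge m$ elsewhere. Therefore
\begin{equation}\label{eq:hprime}
 L|h'|\le\bigl(|m'|+|(m^*)'|\bigr)/m^*\qquad\text{a.e.}
\end{equation}

It remains to estimate $(m^*)'$. Put $f=\sqrt m$. Let $z$ be a point at
which $m$ and $m^*$ are differentiable, and choose $r$ with
$m^*(z)=U_r(z)$. Then $(m^*)'(z)=U_r'(z)$, which equals $m'(z)$ if $r=0$.
If $r\ne0$, let $\overline m$ be the mean of $m$ between $z$ and $z+r$.
Direct differentiation gives $r\partial_rU_r=2(\overline m-U_r)$ and
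$r\partial_zU_r=2(\overline m-m)$. The first expression vanishes at the
maximum, so $(m^*)'=2(m^*-m)/r$ at $z$. Since $\sqrt{m^*(z)}$ is at most
the maximum of $f$ between $z$ and $z+r$,
\[
 |(m^*)'|\le\frac{4\sqrt{m^*}}{|r|}\bigl(\sqrt{m^*}-f\bigr)
 \le4\sqrt{m^*}\,\mathcal Mf',
\]
where $\mathcal M$ is the uncentered Hardy--Littlewood maximal operator.
Also $|m'|=2f|f'|\le2\sqrt{m^*}\,\mathcal Mf'$ a.e. By \eqref{eq:hprime},
$L\sqrt m\,|h'|\le6\mathcal Mf'$ a.e., and the maximal theorem gives
\eqref{eq:line3}.
\end{proof}

\subsection{A paraboloid with an adaptive edge}
For the rest of this section $\Omega$ is flat and $M\ge1$. Distances and
balls are those of $\R^d/\Gamma$. A \emph{density} is a function
$\rho\ge0$ that vanishes outside $\Omega$ and satisfies $\int\rho\le M$.
Given $0<\varepsilon\le1$ and $0<\zeta\le1/2$, we set
$\eta=\varepsilon/M$, $\kappa=8^{-2d-4}$ and, for $n\ge1$,
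\begin{equation}\label{eq:parameters}
 \ell_n=8^{-n}\eta,\qquad \lambda_n=\zeta\ell_n^{1+d/2},\qquad
 w_n=(1-\kappa)\kappa^{n-1}.
\end{equation}
Then $2\lambda_n\le\ell_n$, $\sum w_n=1$ and $\sum w_n\lambda_n^{-3}<\infty$.

\begin{lemma}\label{lem:edge}
Let $x_0\in\Omega$, $R>0$ and $\sigma(x)=\dist(x,x_0)^2/R^2$. There is a
functional $\Psi_{x_0,R}$ on densities satisfying
\begin{equation}\label{eq:sandwich}
 \int(1-\sigma)_+\rho\le\Psi_{x_0,R}(\rho)\le\int(1+\eta-\sigma)_+\rho .
\end{equation}
Moreover, for each density $\rho$ there are smooth nondecreasing
functions $F_n:\R\to[0,1]$ with the following properties, where $C$ is an
absolute constant.
\begin{enumerate}
\item[(a)] $F_n(s)=0$ for $s\le1+2\ell_n-\lambda_n$, and $F_n(s)=1$ for
$s\ge1+5\ell_n$. Also $F_n'\le C/\ell_n$, and
$|F_n^{(j)}|\le C\lambda_n^{-j}$ for $j\le3$.
\item[(b)] If $F_n'(s)\ne0$, then
$\int_{\{|\sigma-s|\le\lambda_n\}}\rho\le16M\lambda_n/\ell_n$.
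\item[(c)] With $F=\sum w_nF_n$, the weight
$\Phi_{x_0,R}(x)=\int_{\sigma(x)}^\infty(1-F(s))\dd s$ supports
$\Psi_{x_0,R}$ at $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth convex function $b$ with $b(s)=s_+$ for $|s|\ge1$, and put
$b_n(s)=\lambda_nb(s/\lambda_n)$. Then $s_+\le b_n(s)\le(s+\lambda_n)_+$,
and $b_n''$ is a probability density supported in
$[-\lambda_n,\lambda_n]$. The function
\[
 W_n(a)=\int b_n(1+a-\sigma)\rho
\]
is convex, with $0\le W_n'\le M$. Define
\[
 \Psi_{x_0,R}(\rho)=\sum_{n\ge1}\frac{w_n}{\ell_n}\int_{2\ell_n}^{3\ell_n}
 \max_{a\in\R}\Bigl(W_n(a)-\frac M{2\ell_n}(a-\tau)^2\Bigr)\dd\tau ,
\]
and let $a_n(\tau)$ be the largest maximizer. The maximizers are contact
points of the concave majorant of $W_n(a)-Ma^2/(2\ell_n)$, so this is
again the projection of \cite{Yang}, parametrized by slope. The
first-order condition reads
\begin{equation}\label{eq:first}
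 a_n(\tau)=\tau+\frac{\ell_n}MW_n'(a_n(\tau))\in[2\ell_n,4\ell_n].
\end{equation}
Since $4\ell_n+\lambda_n\le\eta$, this gives the upper bound in
\eqref{eq:sandwich}. The choice $a=\tau$ gives the lower bound.

Let $\tau<\tau'$. Comparing each of the two maximizers with the other and
adding the inequalities, we get $a_n(\tau)\le a_n(\tau')$. Since $W_n'$ is
nondecreasing, \eqref{eq:first} improves this to
\begin{equation}\label{eq:expand}
 a_n(\tau')-a_n(\tau)\ge\tau'-\tau .
\end{equation}
Set
\[
 F_n(s)=1-\frac1{\ell_n}\int_{2\ell_n}^{3\ell_n}b_n'(1+a_n(\tau)-s)\dd\tau .
\]
Using the same points $a_n(\tau)$ as competitors for another density
proves (c). By \eqref{eq:expand}, the set of $\tau$ with
$|1+a_n(\tau)-s|\le\lambda_n$ has measure at most $2\lambda_n$. As
$b_n''\le C/\lambda_n$, we obtain $F_n'\le C/\ell_n$. The rest of (a)
follows from \eqref{eq:first} and the definition of $b_n$.

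Finally, suppose that $F_n'(s)\ne0$. Then $|1+a-s|\le\lambda_n$ for some
$a=a_n(\tau)$. Comparing $a$ with $a\pm4\lambda_n$ gives
\[
 W_n(a+4\lambda_n)+W_n(a-4\lambda_n)-2W_n(a)\le16M\lambda_n^2/\ell_n .
\]
The corresponding second difference of $b_n$ at a point $t$ equals
$\int(4\lambda_n-|t-t'|)_+b_n''(t')\dd t'$. It is nonnegative, and at
least $\lambda_n$ when $|t|\le2\lambda_n$. Hence the set
$\{|1+a-\sigma|\le2\lambda_n\}$ has mass at most $16M\lambda_n/\ell_n$,
which proves (b).
\end{proof}

\subsection{Selection of the balls}
We now maximize over the centers and the radius. A set is
\emph{$r$-separated} if its distinct points are at distance at least $r$.

\begin{lemma}\label{lem:balls}
There are $R_0=R_0(\Omega,M,\varepsilon)>0$ and a functional $\Psi$ on
densities, with values in $[0,2M]$, such that the following holds. For
each density $\rho$ there are $R\in[R_0,1]$ and a finite, possibly empty,
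$4R$-separated set $S\subset\Omega$ such that:
\begin{enumerate}
\item[(a)] Balls of radius $2R$ are Euclidean, and
$(x-x_0)\cdot\nu(x)\ge0$ for $x_0\in S$ and
$x\in\partial\Omega\cap B(x_0,2R)$.
\item[(b)] The weight $\Phi=\sum_{x_0\in S}\Phi_{x_0,R}$ supports $\Psi$
at $\rho$.
\item[(c)] $\int_{B(y,R/2)}\rho\le16\varepsilon$ for every $y\in\Omega$
with $\dist(y,S)\ge R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda=19\eta^{-1/2}$, $N=\lceil M/\varepsilon\rceil+3$ and
$R_i=\Lambda^iR_0$ for $0\le i\le N$. We take $R_0$ so small that
$R_N\le1$, balls of radius $2R_N$ are Euclidean, and the signed distance
to $\partial\Omega$ is smooth within distance $4R_N$ of $\partial\Omega$.
Let $X_i$ be a maximal $R_i/\Lambda$-separated subset of
$\{x\in\Omega:\dist(x,\partial\Omega)\ge R_i/\Lambda\}$. Every point of
$\Omega$ lies within $2R_i/\Lambda$ of $X_i$. If $x_0\in X_i$ and
$x\in\partial\Omega\cap B(x_0,2R_i)$, Taylor's formula for the signed
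distance gives
\[
 R_i/\Lambda\le\dist(x_0,\partial\Omega)\le(x-x_0)\cdot\nu(x)+C_\Omega R_i^2 .
\]
After decreasing $R_0$, we thus have (a) for $R=R_i$ and all centers in $X_i$.

A \emph{configuration} is a pair $(i,S)$, where $0\le i\le N$ and
$S\subset X_i$ is finite and $4R_i$-separated. Define
\[
 \Psi(\rho)=\max_{(i,S)}\Bigl(\sum_{x_0\in S}\Psi_{x_0,R_i}(\rho)
   -\varepsilon(i+|S|)\Bigr).
\]
The maximum is attained. Indeed, a center with
$\Psi_{x_0,R_i}(\rho)<\varepsilon$ can be deleted with profit, and by
\eqref{eq:sandwich} only finitely many other centers exist. To a
configuration we associate the function
$q=\sum_{x_0\in S}(1-\dist(\cdot,x_0)^2/R_i^2)_+$, with values in $[0,1]$.
The balls $B(x_0,2R_i)$ are disjoint and $\eta M=\varepsilon$, so
\begin{equation}\label{eq:q}
 \int q\rho\le\sum_{x_0\in S}\Psi_{x_0,R_i}(\rho)\le\int q\rho+\varepsilon .
\end{equation}
The configuration $(0,\emptyset)$ has value zero. Hence
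$0\le\Psi\le2M$, and every maximizer satisfies $i+|S|\le N-2$. Fix a
maximizer $(i,S)$ and put $R=R_i$. Then (b) follows from
Lemma~\ref{lem:edge}(c).

To prove (c), we build a competitor that also covers $y$. Start with
$Y_{i+1}=S\cup\{y\}$. If $Y_l$ is not $8R_l$-separated, let $Y_{l+1}$ be a
maximal $8R_l$-separated subset of it. Each step removes a point, so
\[
 l+|Y_l|\le i+|S|+2\le N
\]
throughout, and we arrive at an index $l$ for which $Y_l$ is
$8R_l$-separated. Every point of $S\cup\{y\}$ lies within
$8\sum_{j<l}R_j\le16R_l/\Lambda$ of $Y_l$. Moving each point of $Y_l$ by
at most $2R_l/\Lambda$ into $X_l$, we obtain a configuration $(l,S')$.
Let $q'$ be its associated function.

The set $\mathcal U=\bigcup_{x\in S\cup\{y\}}B(x,R)$ lies within
$19R_l/\Lambda$ of $S'$. Thus $q'\ge1-\eta$ on $\mathcal U$, while $q=0$
outside $\mathcal U$. By maximality and \eqref{eq:q},
$\int q'\rho\le\int q\rho+3\varepsilon$. Therefore
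\[
 \int_{\mathcal U}(1-q)\rho\le3\varepsilon+\eta M=4\varepsilon .
\]
If $\dist(y,S)\ge R$, then $1-q\ge1/4$ on $B(y,R/2)$, and (c) follows.
\end{proof}

\section{Virial inequalities}\label{sec:virial}

Call a real, compactly supported function $\Phi\in W^{3,\infty}(\Omega)$
\emph{admissible} if it satisfies $\partial_\nu\Phi\le0$ in the Dirichlet
case, or $\partial_\nu\Phi=0$ in the Neumann case. Put
$\beta=2(p-1)/(p+1)$ and
\[
 \V(\Phi,v)=\int_\Omega\Bigl(4\nabla^2\Phi(\nabla v,\nabla\bar v)
 +\nabla\Delta\Phi\cdot\nabla|v|^2-\beta\,\Delta\Phi\,|v|^{p+1}\Bigr).
\]

\subsection{Convexity along the flow}
The next lemma takes the place of differentiating the multiplier in time.

\begin{lemma}\label{lem:time}
Let $u$ be a solution on $[0,T]$, let $Y:[0,T]\to[0,\infty)$, and let
$f\in C([0,T])$. Suppose that there are admissible weights $\Phi_s$,
uniformly bounded in $L^\infty$, such that for all $s,t\in[0,T]$,
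\begin{equation}\label{eq:barrier}
 Y(t)\ge Y(s)+\int_\Omega\Phi_s\bigl(|u(t)|^2-|u(s)|^2\bigr),\qquad
 \V(\Phi_s,u(s))\ge f(s).
\end{equation}
Then $\int_0^T\min\{t,T-t\}f(t)\dd t\le Y(0)+Y(T)$.
\end{lemma}

\begin{proof}
We first recall the virial identity for a fixed admissible weight $\Phi$.
Let $V(t)=\int\Phi|u(t)|^2$ and $Au=2\nabla\Phi\cdot\nabla u+(\Delta\Phi)u$.
Then $V'=\im\int\bar uAu$. The operator $A$ is skew-symmetric on $H^1_0$,
and on $H^1$ if $\partial_\nu\Phi=0$. Taking difference quotients, we see
that $V\in C^2$ and
\[
 V''=2\im\int\overline{\partial_tu}\,Au
    =-2\re\int\bigl(\Delta\bar u+|u|^{p-1}\bar u\bigr)Au .
\]
Since $Au\in H^1$, we may integrate by parts, using
\[
 2\re(\nabla\bar u\cdot\nabla Au)=4\nabla^2\Phi(\nabla u,\nabla\bar u)
 +\nabla\Delta\Phi\cdot\nabla|u|^2
 +2\operatorname{div}(|\nabla u|^2\nabla\Phi).
\]
Under either boundary condition this gives
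\begin{equation}\label{eq:virial}
 V''=\V(\Phi,u)-2\int_{\partial\Omega}\partial_\nu\Phi\,|\partial_\nu u|^2
 \ge\V(\Phi,u).
\end{equation}

Exchanging $s$ and $t$ in \eqref{eq:barrier} shows that $Y$ is
continuous. Choose $H$ with $H''=f$. We claim that $Y-H$ is convex. If
not, there are an affine function $l$ and $e>0$ such that $Y-H-l+et^2$
has a local maximum at some $s\in(0,T)$. Let $V$ correspond to $\Phi_s$.
By \eqref{eq:barrier}, $V-H-l+et^2$ also has a local maximum at $s$. But
by \eqref{eq:virial} its second derivative there is at least $2e$. This
proves the claim, and so
\[
 \int_0^T\min\{t,T-t\}f\dd t=H(0)+H(T)-2H(T/2)\le Y(0)+Y(T)-2Y(T/2).
 \qedhere
\]
\end{proof}

\subsection{The mass-critical case}
Let $\Omega$ be flat and $p=1+4/d$. Extend $v\in H^1_0(\Omega)$ by zero.
Let $Z\subset\Omega$ be measurable, let $Z_r$ be its $r$-neighborhood, and
assume that balls of radius $2r$ are Euclidean. Then
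\begin{equation}\label{eq:localGN}
 \int_Z|v|^{p+1}\le C_d\Bigl(\sup_{y\in Z}\int_{B(y,r)}|v|^2\Bigr)^{2/d}
 \int_{Z_r}\bigl(|\nabla v|^2+r^{-2}|v|^2\bigr).
\end{equation}
Indeed, the balls of radius $r$ about a maximal $r$-separated subset of
$Z$ cover $Z$ with bounded overlap, and we apply the Gagliardo--Nirenberg
inequality on each of them.

\begin{proposition}\label{prop:critical}
Assume case \textup{(i)} with $M\ge1$. We can choose
$\varepsilon=\varepsilon(d)$ and $\zeta=\zeta(d,M)$ so that the following
holds. Let $v\in H^1_0(\Omega)$ with $M(v)\le M$ and $E(v)\le0$, and let
$\Phi$ be the weight of Lemma~\ref{lem:balls} for $\rho=|v|^2$. Then
$\Phi$ is admissible, $0\le\Phi\le2$, and
\[
 \V(\Phi,v)\ge-16E(v)-C(\Omega,M).
\]
\end{proposition}

\begin{proof}
On each ball $B(x_0,2R)$ with $x_0\in S$, write $F_n$ and $F_n'$ for the
functions $F_n(\sigma(x))$ and $F_n'(\sigma(x))$ belonging to that center.
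Outside these balls put $F_n=1$ and $F_n'=0$. Let $F=\sum w_nF_n$ and
$F'=\sum w_nF_n'$. On $B(x_0,2R)$ we have
\[
 \nabla\Phi=2R^{-2}(F-1)(x-x_0),
\]
so $\partial_\nu\Phi\le0$ by Lemma~\ref{lem:balls}(a). By
Lemma~\ref{lem:edge}(a), $0\le\Phi\le2$. Since
$\sum w_n\lambda_n^{-3}<\infty$ and $R\ge R_0$, the $C^4$ norm of $\Phi$
is bounded independently of $v$. Thus $\Phi$ is admissible, and
\[
 \int\nabla\Delta\Phi\cdot\nabla|v|^2=-\int\Delta^2\Phi\,|v|^2\ge-C .
\]
Differentiate $\nabla\Phi$ and use that $F'\ge0$, with $\sigma\le2$ on its
support. Everywhere in $\Omega$ we obtain
\[
 \tfrac12R^2\nabla^2\Phi\ge(F-1)I,\qquad
 \tfrac12R^2\Delta\Phi\le d(F-1)+4F'.
\]
Here $\beta=4/(d+2)$, so $d\beta=8/(p+1)\le6$ and $4\beta\le6$. It follows that
\begin{equation}\label{eq:critical}
 \tfrac12R^2\V(\Phi,v)\ge-8E(v)+4\int F|\nabla v|^2
  -6\int(F+F')|v|^{p+1}-C .
\end{equation}

We estimate the nonlinear term one layer at a time. Put
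$r_n=\lambda_nR/4$. If $\sigma(y)\le2$, then
$|\sigma-\sigma(y)|\le\lambda_n$ on $B(y,r_n)$. Since
$2\ell_n-2\lambda_n\ge\ell_n>5\ell_{n+1}$, Lemma~\ref{lem:edge}(a) shows that
\[
 F_{n+1}=1\quad\text{on the $r_n$-neighborhood of }\{F_n>0\}.
\]
Note also that $\{F_n'\ne0\}\subset\{F_n>0\}$. Let $y\in\Omega$. If
$F_n(y)>0$, then $\dist(y,S)\ge R$, and $B(y,r_n)$ has mass at most
$16\varepsilon$ by Lemma~\ref{lem:balls}(c). If $F_n'(y)\ne0$, then
$B(y,r_n)$ has mass at most $16M\zeta\ell_n^{d/2}$ by
Lemma~\ref{lem:edge}(b) and \eqref{eq:parameters}. We apply
\eqref{eq:localGN} to these two sets, and use $F_n\le1$ and
$F_n'\le C/\ell_n$. The powers of $\ell_n$ cancel, and we get
\[
 \int(F_n+F_n')|v|^{p+1}\le C_d\bigl(\varepsilon^{2/d}+(M\zeta)^{2/d}\bigr)
 \Bigl(\int F_{n+1}|\nabla v|^2+\frac M{r_n^2}\Bigr).
\]
Choose $\varepsilon$ and $\zeta$ so that
$C_d(\varepsilon^{2/d}+(M\zeta)^{2/d})\le\kappa/2$. Multiply by $w_n$, use
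$\kappa w_n=w_{n+1}$, and sum over $n$. Since $\sum w_nr_n^{-2}\le C$,
\[
 \int(F+F')|v|^{p+1}\le\frac12\int F|\nabla v|^2+C .
\]
Inserting this in \eqref{eq:critical} gives
$\frac12R^2\V(\Phi,v)\ge-8E(v)-C$. The result follows from $R_0\le R\le1$
and $E(v)\le0$.
\end{proof}

\subsection{The mass-supercritical case}\label{subsec:super}
Let $\Omega$ be compact or flat, and let $0<\delta<1/2$. We can cover
$\Omega$ by charts $O_j$, with overlap at most some number $N_0$ and with
uniform bounds on the derivatives of the metric, as follows. The image of
$O_j$ is a cube $(-r,r)^d$ or a half-cube $(-r,r)^{d-1}\times[0,r)$, with
$r\le1$. The matrix $(\nabla x_a\cdot\nabla x_b)_{a,b}$ has its
eigenvalues in $[1-\delta,1+\delta]$. In a half-cube we use boundary
normal coordinates, so that $\partial_{x_d}=-\nu$ on $\{x_d=0\}$.

We also fix $0\le\chi_j\in C_c^\infty(O_j)$, with uniformly bounded
derivatives, such that
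\[
 \sum_j\chi_j^2=1,\qquad\partial_\nu\chi_j=0 .
\]
These are obtained by normalizing cutoffs that are independent of $x_d$
near the boundary.

\begin{proposition}\label{prop:super}
Assume case \textup{(ii)} or \textup{(iii)}. There are $c_1,c_2>0$,
depending only on $d$ and $p$, and $C=C(\Omega,p,M)$, such that every
solution on $[0,T]$ with $M(u)\le M$ satisfies
\[
 \int_0^T\min\{t,T-t\}\bigl(c_1\|\nabla u(t)\|_{L^2}^2-c_2E(u)-C\bigr)\dd t\le C .
\]
\end{proposition}

\begin{proof}
The number $\delta=\delta(d,p)$ is fixed at the end. Let
$\omega,\xi\in(0,1/8]$ and $L\ge1$, and put $\theta_0=M/\omega$ and
$\theta_1=e^L\theta_0$. We write $C_1$ for constants that depend on $p$,
the charts and the cutoffs, but not on $M,\omega,\xi,L$. Let $\mu_j$,
$K_j$ and $P_j$ be the integrals over $O_j$ of $|u|^2$, $|\nabla u|^2$ and
$|u|^{p+1}$.

Fix $j$ and $k\in\{1,\dots,d\}$. Write $\chi=\chi_j$ and $z=x_k$, let $y$
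denote the other coordinates, and let $J\dd x$ be the volume element. Set
\[
 v=\chi J^{1/2}u,\qquad m(z,t)=\int|v(z,y,t)|^2\dd y .
\]
If the chart is a half-cube and $k=d$, we extend $m$ evenly in $z$. Since
$u(t)\in H^2$, before this extension $m$ belongs to $W^{2,1}$, so $m$ is
Lipschitz. By the Cauchy--Schwarz inequality in $y$,
\[
 \int|\partial_z\sqrt m|^2\dd z\le2\int|\partial_zv|^2\dd x\le C_1(K_j+\mu_j).
\]
Also $\int m\le2\mu_j\le\theta_0/4$. Thus $m(\cdot,t)\in\mathcal D$.

Let $\psi$ and $h$ be given by Lemma~\ref{lem:line} for $m(\cdot,t)$, and
put $\Phi_t=\chi^2\psi(z)$. This weight satisfies $\partial_\nu\Phi_t=0$:
for $k\ne d$ because $\partial_\nu z=0$, and for $k=d$ because $\psi$ is
even. Let $Y_{jk}(t)=\Psi^{(1)}(m(\cdot,t))$, divided by $2$ if $m$ was
extended. Then the first inequality in \eqref{eq:barrier} holds, and
$0\le Y_{jk}\le C_1\mu_j$.

By \eqref{eq:line1}, $\|\psi\|_{C^1}\le C_1\omega$. Hence, on $O_j$,
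\[
 |\nabla^2\Phi_t+\chi^2h\,dz\otimes dz|\le C_1\omega,\qquad
 |\nabla\Delta\Phi_t|\le C_1(\chi^2|h'|+1).
\]
The second bound and \eqref{eq:line3} give
\begin{align*}
 \Bigl|\int\nabla\Delta\Phi_t\cdot\nabla|u|^2\Bigr|
 &\le C_1K_j^{1/2}\Bigl(\int m|h'|^2\dd z+\mu_j\Bigr)^{1/2}\\
 &\le C_1L^{-1}K_j+C_1L\mu_j .
\end{align*}
Next, $\chi^2\le\xi^2+\xi^{1-p}\chi^{p+1}$, so by \eqref{eq:line2},
\[
 \int(1-h)\chi^2|u|^{p+1}\le\xi^2P_j
  +C_1\xi^{1-p}\int_{\{m<\theta_1\}}\int|v|^{p+1}\dd y\dd z .
\]
Put $\gamma=(d-1)(p-1)/4$. Then $\gamma<1$ in case (ii) and $\gamma=1$ in
case (iii). As in \cite{Yang,LY}, we use the Gagliardo--Nirenberg
inequality on each slice, which here is $\R^{d-1}$ or a half-space:
\[
 \int|v|^{p+1}\dd y\le C_1m^{(p-1)/2}\,m^{1-\gamma}
   \Bigl(\int|\nabla_yv|^2\dd y\Bigr)^\gamma .
\]
For $d=1$ the last factor is absent and the bound is trivial. By
H\"older's inequality in $z$,
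\[
 \int(1-h)\chi^2|u|^{p+1}\le\xi^2P_j+C_1\mathcal E_j,\qquad
 \mathcal E_j=\xi^{1-p}\theta_1^{(p-1)/2}\mu_j^{1-\gamma}(K_j+\mu_j)^\gamma .
\]
Collecting these estimates and using $h\le1$, we find
\[
 \V(\Phi_t,u(t))\ge B_{jk}-C_1(\omega+L^{-1}+\xi^2)(K_j+P_j)
  -C_1\mathcal E_j-C_1L\mu_j,
\]
where
\[
 B_{jk}=\int\chi_j^2\bigl(-4|\nabla x_k\cdot\nabla u|^2
   +\beta|\nabla x_k|^2|u|^{p+1}\bigr).
\]

Let $\delta'=\delta/(dN_0)$. Choose $\omega,\xi,L$, independently of $M$,
so that $C_1(\omega+L^{-1}+\xi^2)\le\delta'/2$. We then have
\[
 C_1\mathcal E_j\le\tfrac12\delta'K_j+C\mu_j .
\]
In case (ii) this follows from Young's inequality, for every $M$. In case
(iii) it holds once $\theta_1=e^LM/\omega$ is small enough, and this
condition defines $M_0$. Thus Lemma~\ref{lem:time} applies to $Y_{jk}$
with the continuous function
\[
 f_{jk}=B_{jk}-\delta'(K_j+P_j)-C\mu_j .
\]
The series $\sum_{j,k}|f_{jk}|$ is bounded on $[0,T]$, and
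$\sum_{j,k}Y_{jk}\le C$. We may therefore sum the resulting inequalities:
\begin{equation}\label{eq:summed}
 \int_0^T\min\{t,T-t\}\sum_{j,k}f_{jk}\dd t\le C .
\end{equation}
By the choice of the charts,
\[
 \sum_{j,k}f_{jk}\ge-(4+5\delta)\|\nabla u\|_{L^2}^2
  +\bigl((1-\delta)d\beta-\delta\bigr)\|u\|_{L^{p+1}}^{p+1}-C .
\]
We substitute
$\|u\|_{L^{p+1}}^{p+1}=\frac{p+1}2\|\nabla u\|_{L^2}^2-(p+1)E(u)$. Since
$\frac{p+1}2d\beta=d(p-1)>4$, for small $\delta=\delta(d,p)$ the
right-hand side equals $c_1\|\nabla u\|_{L^2}^2-c_2E(u)-C$ with
$c_1,c_2>0$. Now \eqref{eq:summed} is the assertion.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}
Note that $\int_0^T\min\{t,T-t\}\dd t=T^2/4$. In cases (ii) and (iii),
both \eqref{eq:main} and \eqref{eq:average} therefore follow from
Proposition~\ref{prop:super}.

In case (i) we may assume that $M\ge1$ and $E(u)\le0$. Let $\Psi$ be the
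functional of Lemma~\ref{lem:balls}, with the parameters of
Proposition~\ref{prop:critical}. By that proposition and the conservation
laws, Lemma~\ref{lem:time} applies to $Y(t)=\Psi(|u(t)|^2)$ and the
constant function $f=-16E(u)-C$. Since $Y\le2M$, we obtain
\[
 \tfrac14T^2\bigl(-16E(u)-C\bigr)\le4M,
\]
which gives \eqref{eq:main}. Finally, if $E(u)\le-2C$ with $C$ as in
\eqref{eq:main}, then $|E(u)|/2\le CT^{-2}$. This is the stated bound on
the lifespan.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
The 2D cubic equation is locally well posed in $H^1_0(\Omega)$, with
continuous dependence on compact subintervals of the maximal interval,
and $\|\nabla u(t)\|_{L^2}\to\infty$ at a finite endpoint. See
\cite[Section~3.6]{Caz} for planar domains and \cite{BGT2} for tori. By
the Brezis--Gallou\"et argument \cite{BG}, $H^2$ regularity persists while
the $H^1$ norm stays bounded.

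Let $[t_1,t_2]\ni0$ be a compact interval of existence. Approximate $u_0$
in $H^1$ by data in $H^2\cap H^1_0$ of mass at most $M+1$. The
corresponding solutions eventually exist on $[t_1,t_2]$ and satisfy
\eqref{eq:main} with $C=C(\Omega,3,M+1)$. In the limit,
$E(u_0)\ge-C(1+(t_2-t_1)^{-2})$. The corollary follows with $E_*=2C$.
\end{proof}

\section{Proof of Proposition~\ref{prop:example}}\label{sec:example}

The solutions are standing waves, and the test functions are the boundary
spikes of Ni and Takagi \cite{NT}.

\begin{proof}
Let $Q$ be the positive radial ground state of $\Delta Q-Q+Q^3=0$ on
$\R^2$. It decays exponentially, together with its gradient, and has zero
energy. Put $\mu_*=\frac12\|Q\|_{L^2}^2$. Weinstein's inequality
\cite{Weinstein} states that
$\|v\|_{L^4}^4\le\mu_*^{-1}\|v\|_{L^2}^2\|\nabla v\|_{L^2}^2$ on $\R^2$.
By even reflection, it holds on a half-plane with constant $2/\mu_*$. Let
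$A>2/\mu_*$, and take the cutoffs $\chi_j$ of
Subsection~\ref{subsec:super} for a sufficiently small $\delta$. For
$v\in H^1(\mathbb D)$,
\begin{align*}
 \|v\|_{L^4}^2\le\sum_j\|\chi_jv\|_{L^4}^2
 &\le A^{1/2}\sum_j\|\chi_jv\|_{L^2}\|\nabla(\chi_jv)\|_{L^2}\\
 &\le A^{1/2}M(v)^{1/2}\bigl(\|\nabla v\|_{L^2}^2+C_AM(v)\bigr)^{1/2}.
\end{align*}
Hence, for $0<\mu<\mu_*$, the energy is coercive on
$\{v\in H^1(\mathbb D):M(v)=\mu\}$. By compactness it has a minimizer
$\phi_\mu$. This function solves the stationary equation with the Neumann
condition, lies in $H^2$, and generates a standing wave. It remains to
show that $E(\phi_\mu)\to-\infty$ as $\mu\uparrow\mu_*$.

Fix $x_0\in\partial\mathbb D$, and put
$v_\lambda(x)=\lambda^{-1}Q(|x-x_0|/\lambda)$ and
$\mathcal S_\lambda(v)=\lambda^2E(v)+\frac12M(v)$. The circle of radius
$r\le2$ about $x_0$ meets $\mathbb D$ in an arc of angle
$2\arccos(r/2)=\pi-r+O(r^3)$. Thus $M(v_\lambda)=\mu_*+O(\lambda)$ and
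\[
 \mathcal S_\lambda(v_\lambda)=\frac{\mu_*}2-c\lambda+O(\lambda^2),\qquad
 c=\int_0^\infty\Bigl(\frac{Q'^2}2+\frac{Q^2}2-\frac{Q^4}4\Bigr)r^2\dd r .
\]
Multiplying $Q''+Q'/r=Q-Q^3$ by $r^3Q'$ and integrating shows that
$c=\frac23\int_0^\infty Q'^2r^2\dd r>0$. Since
$\int_{\R^2}(|\nabla Q|^2+Q^2-Q^4)=0$, the derivative of
$\alpha\mapsto\mathcal S_\lambda(\alpha v_\lambda)$ at $\alpha=1$ is
$O(\lambda)$. Choose $\alpha=1+O(\lambda)$ with
$M(\alpha v_\lambda)=\mu_*-\lambda^2$. This changes $\mathcal S_\lambda$
by $O(\lambda^2)$, so
\[
 E(\phi_{\mu_*-\lambda^2})\le E(\alpha v_\lambda)=-c/\lambda+O(1)
 \longrightarrow-\infty\qquad(\lambda\downarrow0).
\]
The same standing waves, taken independent of the periodic variable,
solve the 3D cubic equation on $\mathbb D\times\mathbb T$.
\end{proof}

\end{document}
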